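\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[round]{natbib}
\usepackage[ruled,lined,linesnumbered]{algorithm2e}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\LOCAL}{\textsf{LOCAL}}

\begin{document}

\title{Distributed coloring with almost as few colors as the degeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Degeneracy is a basic measure of the sparsity of a network, and every $d$-degenerate graph can be colored greedily with $d+1$ colors. The greedy procedure, however, needs a vertex ordering that cannot be found locally. The known fast distributed algorithms work with a locally computable substitute for this ordering, and as a result they use about $2d$ colors in the worst case.

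We show that the factor of two can be removed. For every $\eps>0$, we give a deterministic algorithm in the \LOCAL{} model that colors every $n$-vertex $d$-degenerate graph with $(1+\eps)d+O_\eps(1)$ colors in a polylogarithmic number of rounds. The additive term depends neither on $n$ nor on the maximum degree, so the result applies to networks of constant degeneracy with hubs of any size. The algorithm needs only the balls of radius $O_\eps(\log n)$ to be $d$-degenerate. Such graphs therefore have chromatic number at most $(1+\eps)d+O_\eps(1)$, although their degeneracy can be $2d$. Our main tool is a selection theorem that replaces a union bound over the whole network by an error term depending only on the degree. It also shows that a graph of maximum degree $\Delta$ has $\mathrm{poly}(\gamma^{-1}\log\Delta)$ partitions into low-diameter clusters such that each edge is cut by at most a $\gamma$ fraction of them.
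\end{abstract}

\section{Introduction}

Vertex coloring is among the most studied problems in distributed computing; see the monograph of \cite{BE13}. Much of the literature aims for $\Delta+1$ colors, where $\Delta$ is the maximum degree. For a sparse network with a few hubs this is far more than necessary, and a long line of work instead measures the number of colors against a sparsity parameter, either the arboricity $a$ or the degeneracy $d$. The two are related by $a\le d\le 2a-1$.

\begin{definition}[Degeneracy, \cite{LW70}]
A graph is \emph{$d$-degenerate} if its vertices can be ordered so that each one has at most $d$ earlier neighbors. It is \emph{$d$-degenerate within radius $r$} if every ball of radius $r$ induces a $d$-degenerate subgraph.
\end{definition}

Coloring greedily along such an ordering uses $d+1$ colors, and the complete graph shows that this is best possible. We ask how close one can come to this bound in the \LOCAL{} model of \cite{Lin92}. In this model each vertex is a processor with a unique $O(\log n)$-bit identifier, and it knows $n$ and $d$. The vertices exchange messages of any size with their neighbors in synchronous rounds, and the cost of an algorithm is the number of rounds.

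The literature offers several algorithms, summarized in Table~\ref{tab:known}. They rest on the fact that a constant fraction of the vertices of a sparse graph have degree at most about $2a$. Since a $d$-degenerate graph can have arboricity $d$, none of them guarantees fewer than $2d$ colors. \cite{BCG20} obtain $d+o(d)$ colors for large $d$ in the streaming, query, massively parallel and congested clique models. Their method collects whole subgraphs at one machine, and their bound in the \LOCAL{} model is at least of order $a\log n$. More recently, \cite{LLP26} proposed the degeneracy as the natural target for distributed coloring of hyperbolic random graphs. To our knowledge, it has remained open whether any factor below two can be reached in polylogarithmically many rounds on general graphs.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
Source & Colors & Rounds\\
\hline
\cite{BE10} & $\lfloor(2+\eps)a\rfloor+1$ & $O(\eps^{-1}a\log n)$\\
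\cite{GL17} & $(2+\eps)a+O(\log n\log\log n)$ & $O(\log n)$, randomized\\
\cite{ABBE19} & $2a$, for $a\ge2$ & $O(a^4\log^3 n)$\\
Theorem~\ref{thm:main} & $(1+\eps)d+O_\eps(1)$ & $O_\eps(\log^{O(1)}n)$\\
\hline
\end{tabular}
\caption{Distributed coloring of graphs of arboricity $a$ and degeneracy $d$.}
\label{tab:known}
\end{table}

\paragraph{Example:}
Consider the $d$-th power of a long path. It has degeneracy $d$ and arboricity $d$. Away from its ends it looks exactly like the $d$-th power of a long cycle, which is $2d$-regular. In every ordering of the latter graph, the last vertex has $2d$ earlier neighbors. Thus a fast algorithm cannot rank the vertices so that each has fewer than $2d$ earlier neighbors, even on the power of a path. Related lower bounds for approximating core numbers and degeneracy within a factor below two are proved by \cite{CSS19} and \cite{BCF26}.

\medskip
Our main result is that this obstacle to finding an ordering is not an obstacle to finding a coloring.

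\begin{theorem}[Coloring with almost $d$ colors]\label{thm:main}
There is an absolute constant $c$, and for every $\eps>0$ a constant $C_\eps$, with the following property. A deterministic \LOCAL{} algorithm properly colors every graph on $n\ge2$ vertices that is $d$-degenerate within radius $C_\eps\log n$, using at most
\[
(1+\eps)d+C_\eps
\]
colors and at most $C_\eps\log^c n$ rounds. In particular, this holds for all $d$-degenerate graphs.
\end{theorem}

The leading coefficient of $d$ is optimal because of complete graphs. For fixed $d$, at least $\Omega(\log n)$ rounds are needed even on trees \citep{Lin92}. Forgetting the algorithm, we obtain a purely structural statement.

\begin{corollary}[Locally degenerate graphs]\label{cor:local}
An $n$-vertex graph that is $d$-degenerate within radius $C_\eps\log n$ has chromatic number at most $(1+\eps)d+C_\eps$.
\end{corollary}

\begin{remark}\rm
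Corollary~\ref{cor:local} does not follow from greedy coloring, since the power of a cycle has degeneracy $2d$. It also fails if we assume only that the balls are $(d+1)$-colorable, which is the setting of \cite{KST84}. Under that assumption the chromatic number can be $2d+1$ even for balls of radius polynomial in $n$; see \cite{Bog13} and \cite{CDG24}.
\end{remark}

\begin{remark}\rm
A word on the method is in order. We color the graph in many small steps, in the spirit of the nibble of \cite{Rod85}. Each step takes a random sample of the vertices and a small palette, as in the low-degeneracy partition of \cite{BCG20}. It colors the sample greedily inside low-diameter clusters, and different steps may use incompatible orderings. Every vertex needs most steps to suit it. Independent random choices of clusters and palettes would ensure this only with order $\log n$ steps, which we cannot afford when $d$ is a constant. The local lemma does not apply to these choices either, because each of them is shared by an entire cluster. Theorem~\ref{thm:select} removes this difficulty.
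\end{remark}

The rest of the paper is organized as follows. In Section~\ref{sec:select} we prove the selection theorem, Theorem~\ref{thm:select}, and deduce the result on low-diameter partitions. In Section~\ref{sec:layouts} we construct a family of local orderings, together with levels that reduce a graph with hubs to pieces of maximum degree $O_\eps(d)$. Section~\ref{sec:coloring} describes the coloring algorithm and proves Theorem~\ref{thm:main}. Section~\ref{sec:discussion} lists questions that remain.

\section{Local selection on graphs of bounded degree}\label{sec:select}

In this section, we show that the vertices of a bounded-degree graph can each choose a short sequence of options so that neighbors almost always agree, and so that each edge avoids its forbidden options about as often as a random choice would. We first construct real vectors with good equidistribution properties in Lemma~\ref{lem:walk}. We then round them to binary choices in Lemma~\ref{lem:choices}, and iterate the rounding.

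\paragraph{Notation and known results.}
We write $[k]=\{1,\dots,k\}$, $\log$ for the binary logarithm, and $\|\cdot\|$ for the Euclidean norm. The number $N$ is an upper bound on the number of vertices, known to all of them. An event holds \emph{with high probability} if it fails with probability at most $N^{-c_0}$, for any constant $c_0$ fixed in advance. A partition of the vertex set \emph{cuts} an edge if the endpoints lie in different parts, which we call \emph{clusters}. We use the following five results.
\begin{enumerate}[(F1)]
\item \emph{Low-diameter partitions} (\citealp{MPX13}, with truncated shifts). For $0<\gamma\le1/2$ there is $D=O(\gamma^{-1}\log(N/\gamma))$ such that in $O(D)$ rounds one can compute a random partition that cuts each edge with probability at most $\gamma$, and each of whose clusters lies in a ball of radius $D$.
\item \emph{Local lemma} \citep{MT10}. Suppose that $N^{O(1)}$ events are each determined by independent variables held in the neighborhood of one vertex. If each has probability at most $p$ and shares variables with at most $s$ others, where $ep(s+1)\le1/2$, then an assignment avoiding all of them can be found in $O(\log^2N)$ rounds with high probability.
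\item \emph{Sequential procedures} \citep{LS93,GKM17}. Suppose a procedure visits the vertices in an arbitrary order, and at each visit reads and writes only within distance $r$. Then it can be executed, for some order, in $r\log^{O(1)}N$ rounds with high probability.
\item \emph{Derandomization} \citep{GHK18,RG20}. If a randomized $t$-round algorithm finds a proper $K$-coloring with probability at least $1-n^{-2}$ on each graph of some class, then a deterministic algorithm does so in $t\log^{O(1)}n$ rounds.
\item \emph{The inequality of} \cite{ET48}. For real numbers $(x_c)_{c\in S}$, an arc $I\subseteq\mathbb R/2\pi\mathbb Z$ and an integer $J\ge1$,
\[
\Big|\#\{c\in S:x_c\in I\}-\frac{|I|}{2\pi}|S|\Big|=O\Big(\frac{|S|}{J}+\sum_{\nu=1}^J\frac1\nu\Big|\sum_{c\in S}e^{i\nu x_c}\Big|\Big).
\]
\end{enumerate}

\begin{theorem}[Local selection]\label{thm:select}
There is an absolute constant $C_1$ with the following property. Let $H$ have at most $N$ vertices and maximum degree at most $\Delta$, where $\Delta\ge2$. Let $O_1,\dots,O_m$ be sets of options, each of size $2^r$ and known to all vertices. Suppose that the endpoints of each edge $e$ know forbidden sets $B_{e,j}\subseteq O_j$ for $j\in[m]$. Then in $(m2^r\log N)^{O(1)}$ rounds, with high probability, each vertex $v$ can choose options $o_j(v)\in O_j$ so that for every edge $e=uv$,
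\[
\frac1m\,\#\big\{j:\ o_j(u)\ne o_j(v)\text{ or }o_j(u)\in B_{e,j}\big\}\ \le\ \frac1m\sum_{j=1}^m\frac{|B_{e,j}|}{2^r}+C_1m^{-1/40}\log^2\Delta .
\]
\end{theorem}

The first term on the right is what a single uniformly random choice, shared by all vertices, would give in expectation. The point of the theorem is that the second term depends on neither $N$ nor $r$. We give the proof in Section~\ref{sec:halving}.

\subsection{Equidistributed vectors from a random walk}

\begin{lemma}[Equidistributed vectors]\label{lem:walk}
Let $k$ exceed a suitable absolute constant, and put $\beta=k^{-1/10}$. Let $H$ have at most $N$ nodes and maximum degree at most $3$, and let each node $z$ hold at most three subsets of $[k]$. In $(k\log N)^{O(1)}$ rounds, with high probability, one can compute vectors $x(z)\in\mathbb R^k$ such that:
\begin{enumerate}[(i)]
\item $\|x(z)-x(z')\|^2\le 200\,\beta\ln(1/\beta)\,k$ for every edge $zz'$;
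\item $\big|\sum_{c\in S}e^{i\nu x_c(z)}\big|\le2\beta k$ for every set $S$ held by $z$ and every integer $1\le\nu\le1/\beta$.
\end{enumerate}
\end{lemma}

All nodes follow almost the same random walk. Each node projects its increments so that the quantities in (i) and (ii) do not change to first order. Such constrained walks are familiar from discrepancy theory \citep{Ban10,LM15}. In a large network some nodes will meet an increment that the projection changes too much. These nodes skip the increment, and the walk is slowed down smoothly around them. Algorithm~\ref{alg:walk} makes this precise, with parameters
\[
\tau=4\ln(1/\beta),\qquad R=\lceil\beta^{-1}\ln(1/\beta)\rceil,\qquad h_*=\beta^{10},\qquad g_*=\lceil 2h_*^{-1}\ln(N^{c_0+1}/\beta)\rceil .
\]

\begin{algorithm}[ht]
\DontPrintSemicolon
Set $x(z)=0$, $r_0(z)=1$ and $a_0(z)=0$ for all $z$.\;
\For{$g=1$ \KwTo $g_*$}{
Call $z$ \emph{active} if $r_{g-1}(z)\ge\beta$.\;
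Independently for each $c\in[k]$, sample a partition from (F1) with $\gamma=\beta$, and give its clusters independent uniform signs. Let $\xi_c(z)$ be the sign of the cluster of $z$.\;
Let $\psi(z)$ be the orthogonal projection of $\xi(z)$ onto the span of the vectors $x(z)-x(z')$, for neighbors $z'$, and of the real and imaginary parts of the vectors $(\mathbf 1_{c\in S}\,e^{i\nu x_c(z)})_{c\in[k]}$, for $S$ and $\nu$ as in (ii).\;
Call $z$ \emph{unlucky} if $\|\psi(z)\|>\beta^{-2}$, or if $\xi(z)$ and $\xi(z')$ differ in more than $2\beta k$ coordinates for some neighbor $z'$. Otherwise call $z$ \emph{lucky}.\;
Let $a_g(z)$ be the maximum of $0$ and of $a_{g-1}(y)+R-\dist(y,z)$ over all active unlucky nodes $y$.\;
Put $h_g(z)=h_*(1-\beta)^{a_g(z)}$, \ $\varphi_g(z)=h_g(z)r_{g-1}(z)$ \ and \ $r_g(z)=r_{g-1}(z)-\varphi_g(z)$.\;
If $z$ is lucky, add $\sqrt{\tau\varphi_g(z)}\,\big(\xi(z)-\psi(z)\big)$ to $x(z)$.\;
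}
\caption{The projected random walk}
\label{alg:walk}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
Throughout, $\beta$ is smaller than a suitable absolute constant. Since $a_g\le gR$, the whole algorithm takes $(k\log N)^{O(1)}$ rounds. We refer to the iterations as generations.

\emph{Every node becomes inactive.} Condition on the generations before $g$. The vector $\xi(z)$ is uniform in $\{\pm1\}^k$, and it is projected onto a fixed space of dimension at most $9/\beta$. Hoeffding's inequality, applied to an orthonormal basis of this space, gives
\[
\Pr\big(\|\psi(z)\|>\beta^{-2}\big)\le(18/\beta)\exp(-\beta^{-3}/18).
\]
By Chernoff's bound, the second cause of bad luck has probability at most $3e^{-\beta k/3}$. Thus $z$ is unlucky with probability at most $p=\exp(-\beta^{-2})$. Define
\[
Y_g=\sum_{z:\,r_g(z)\ge\beta}r_g(z),\qquad B_g=\sum_{z:\,a_g(z)>0}4^{a_g(z)} .
\]
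In a graph of maximum degree $3$ we have $\sum_z4^{-\dist(y,z)}\le3$ for every $y$. There are at most $Y_{g-1}/\beta$ active nodes, so the conditional expectation of $B_g$ satisfies
\[
\E B_g\le 3\cdot4^Rp\sum_{y\text{ active}}4^{a_{g-1}(y)}\le3\cdot4^Rp\,\big(B_{g-1}+Y_{g-1}/\beta\big).
\]
A node with $a_g(z)=0$ has $r_g(z)=(1-h_*)r_{g-1}(z)$, and hence $Y_g\le(1-h_*)Y_{g-1}+B_g$. As $6\cdot4^Rp/\beta\le h_*/2$, it follows that
\[
\E(Y_g+B_g)\le(1-h_*/2)(Y_{g-1}+B_{g-1}).
\]
Initially $Y_0+B_0\le N$. By Markov's inequality, $Y_{g_*}<\beta$ with probability at least $1-N^{-c_0}$, and then $r_{g_*}(z)<\beta$ for all $z$. We assume this from now on. The remaining argument is deterministic.

\emph{Two properties of the numbers $\varphi_g$.} Note that $\sum_g\varphi_g(z)\le1$. Suppose $z$ is active and unlucky in generation $g$. Then $a_g(z)\ge a_{g-1}(z)+R$, and $(1-\beta)^R\le\beta$. Thus $\varphi_g(z)\le\beta\varphi_{g-1}(z)$ if $g\ge2$, and $\varphi_g(z)\le\beta$ if $g=1$. The generations in which $z$ is inactive contribute at most $\beta$ to $\sum_g\varphi_g(z)$. Therefore
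\begin{equation}\label{eq:unlucky}
\sum_{g:\,z\text{ unlucky}}\varphi_g(z)\le3\beta,\qquad\sum_{g:\,z\text{ lucky}}\varphi_g(z)\ge1-4\beta\ge\tfrac12 .
\end{equation}
Next, let $zz'$ be an edge. Then $|a_g(z)-a_g(z')|\le1$, so the smaller of $h_g(z),h_g(z')$ is at least $1-\beta$ times the larger. Take independent uniform variables $U_g\in[0,1]$. The first $g$ with $U_g\le h_g(z)$ takes the value $g$ with probability $\varphi_g(z)$. It differs from the corresponding index for $z'$ with probability at most $\beta$. Hence
\begin{equation}\label{eq:smooth}
\sum_g\Big(\sqrt{\varphi_g(z)}-\sqrt{\varphi_g(z')}\Big)^2\le\sum_g|\varphi_g(z)-\varphi_g(z')|\le2\beta .
\end{equation}

\emph{Proof of (i).} Let $\delta,\delta'$ be the increments of $x(z),x(z')$ in generation $g$, and put $\alpha=\sqrt{\tau\varphi_g(z)}$ and $\alpha'=\sqrt{\tau\varphi_g(z')}$. Both increments are orthogonal to $x(z)-x(z')$, so $\|x(z)-x(z')\|^2$ grows by exactly $\|\delta-\delta'\|^2$. Note that $\|\xi-\psi\|\le\sqrt k$ at every node. If both nodes are lucky, then
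\[
\|\delta-\delta'\|\le|\alpha-\alpha'|\sqrt k+\alpha'\big(2\sqrt{2\beta k}+2\beta^{-2}\big)\le|\alpha-\alpha'|\sqrt k+4\alpha'\sqrt{\beta k},
\]
so that $\|\delta-\delta'\|^2\le2k(\alpha-\alpha')^2+32\beta k\alpha'^2$. If $z$ is unlucky, then $\delta=0$ and
\[
\|\delta-\delta'\|^2\le k\alpha'^2\le2k(\alpha-\alpha')^2+2k\alpha^2 .
\]
The case in which $z'$ is unlucky is symmetric. Summing over $g$ and using \eqref{eq:unlucky} and \eqref{eq:smooth}, we get $\|x(z)-x(z')\|^2\le(4+32+12)\beta\tau k$, which gives (i).

\emph{Proof of (ii).} Let $F=\sum_{c\in S}e^{i\nu x_c(z)}$. It changes only in generations in which $z$ is lucky. In such a generation $\sum_{c\in S}e^{i\nu x_c(z)}\delta_c=0$, by the choice of the projection. Put $s=\nu^2\alpha^2/2$. By Taylor's theorem, the new value $F'$ satisfies
\[
|F'-(1-s)F|\le\frac{\nu^2}2\sum_c|\delta_c^2-\alpha^2|+\frac{\nu^3}6\sum_c|\delta_c|^3 .
\]
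Since $\xi_c^2=1$ and $\|\psi\|\le\beta^{-2}$, the first sum is at most $3\alpha^2\beta^{-2}\sqrt k$ and the second is at most $2\beta^{-2}\alpha^3k$. Now $\sqrt k=\beta^{-5}$, $\nu\le1/\beta$ and $\alpha\le\sqrt\tau\beta^5$. Thus $s\le1$, and the right side is at most $sk(3\beta^3+\sqrt\tau\beta^2)\le s\beta k$. In other words,
\[
|F'|-\beta k\le(1-s)\big(|F|-\beta k\big).
\]
By \eqref{eq:unlucky}, the values of $s$ add up to at least $\tau/4$. At the end, therefore, $|F|\le\beta k+ke^{-\tau/4}=2\beta k$, as required.
\end{proof}

\subsection{Binary choices and repeated halving}\label{sec:halving}

\begin{lemma}[Binary choices]\label{lem:choices}
There is an absolute constant $C_2$ with the following property. Let $H$, $N$ and $\Delta$ be as in Theorem~\ref{thm:select}, let each edge $e$ hold sets $S_e^1,S_e^2\subseteq[k]$, and put $\mathrm{err}(k)=C_2k^{-1/40}\log^2\Delta$. In $(k\log N)^{O(1)}$ rounds, with high probability, one can compute $\kappa(v)\in\{1,2\}^k$ for all $v$ so that for every edge $e=uv$ and $i\in\{1,2\}$,
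\[
\#\{c:\kappa_c(u)\ne\kappa_c(v)\}\le\mathrm{err}(k)\,k,\qquad
\#\{c\in S_e^i:\kappa_c(u)=i\}\le\tfrac12|S_e^i|+\mathrm{err}(k)\,k .
\]
\end{lemma}

\begin{proof}
For bounded $k$ the statement is trivial once $C_2$ is large, so we may assume that $k$ is large. Form a graph with one node for each edge of $H$ and, for each vertex $v$, a binary tree of depth at most $\lceil\log\Delta\rceil$ whose root is $v$ and whose leaves are the nodes of the edges at $v$. This graph has maximum degree at most $3$ and $O(N^2)$ nodes, and the vertices of $H$ can simulate it. Give the node $e$ the sets $S_e^1$, $S_e^2$ and $[k]$, and apply Lemma~\ref{lem:walk}. For every node $z$, set $\kappa_c(z)=1$ if $x_c(z)\in[0,\pi)$ modulo $2\pi$, and $\kappa_c(z)=2$ otherwise.

By (ii) and (F5), for each set $S$ held by $e$ and each arc $I$, the number of $c\in S$ with $x_c(e)\in I$ is within $\beta^{1/3}k$ of $|I||S|/2\pi$. In particular,
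\[
\#\{c\in S^i_e:\kappa_c(e)=i\}\le\tfrac12|S_e^i|+\beta^{1/3}k,
\]
and at most $4\beta^{1/3}k$ coordinates of $x(e)$ lie within $\beta^{1/3}$ of $\pi\mathbb Z$. Let $u$ be an endpoint of $e$. By (i) and the triangle inequality,
\[
\|x(u)-x(e)\|^2\le200\lceil\log\Delta\rceil^2\beta\ln(1/\beta)\,k .
\]
So at most $200\lceil\log\Delta\rceil^2\beta^{1/3}\ln(1/\beta)\,k$ coordinates of $x(u)$ and $x(e)$ differ by $\beta^{1/3}$ or more. Outside these two sets of coordinates, $\kappa_c(u)=\kappa_c(e)$. Thus $\kappa(u)$ and $\kappa(e)$ differ in $O(\beta^{1/4}k\log^2\Delta)$ coordinates. Since $\beta^{1/4}=k^{-1/40}$, both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:select}]
For $s=r,r-1,\dots,0$, each vertex $v$ holds an option $o_{j,y}(v)\in O_j$ for every index $(j,y)\in[m]\times[2^s]$. For $s=r$, all vertices use the same enumeration of $O_j$. Call an index \emph{spoiled} for $e=uv$ if $o_{j,y}(u)\ne o_{j,y}(v)$ or $o_{j,y}(u)\in B_{e,j}$. Initially, the fraction of spoiled indices is $m^{-1}\sum_j|B_{e,j}|2^{-r}$.

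To pass from $s$ to $s-1$, group the indices into the $k=m2^{s-1}$ pairs $\{(j,2y-1),(j,2y)\}$. Let $S_e^i$ be the set of pairs whose $i$-th member is spoiled for $e$, and apply Lemma~\ref{lem:choices}. From the pair $c$, the vertex $v$ keeps the option of its $\kappa_c(v)$-th member. The new index $c$ can be spoiled for $e=uv$ only if $\kappa_c(u)\ne\kappa_c(v)$, or if $\kappa_c(u)=i$ and $c\in S_e^i$ for some $i$. Hence at most
\[
\tfrac12\big(|S_e^1|+|S_e^2|\big)+3\,\mathrm{err}(k)\,k
\]
new indices are spoiled, and the spoiled fraction grows by at most $3\,\mathrm{err}(k)$. The total growth is at most $3\sum_{s\ge0}\mathrm{err}(m2^s)=O(m^{-1/40}\log^2\Delta)$. The options held at $s=0$ are the required ones.
\end{proof}

The following consequence is not needed later, but it illustrates how the theorem is used.

\begin{corollary}[Few low-diameter partitions]\label{cor:partitions}
Let $0<\gamma\le1/2$. Every $n$-vertex graph of maximum degree $\Delta\ge2$ has $m=O(\gamma^{-40}\log^{80}\Delta)$ partitions such that each cluster lies in a ball of radius $O(\gamma^{-1}\log(n/\gamma))$, and each edge is cut by at most $\gamma m$ of the partitions.
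\end{corollary}

\begin{proof}
By (F1) and Chernoff's bound, there are $2^r=O(\gamma^{-1}\log n)$ partitions of this radius such that each edge is cut by at most a $\gamma/2$ fraction of them. Take them as the options for every $j$. For an edge $e$, forbid the partitions that cut $e$. Apply Theorem~\ref{thm:select} with $m=\lceil(2C_1\gamma^{-1}\log^2\Delta)^{40}\rceil$. In the $j$-th new partition, put two vertices together if they chose the same $j$-th option and lie in the same cluster of that option.
\end{proof}

\section{Levels and local orderings of degenerate graphs}\label{sec:layouts}

From now on $G$ is the graph to be colored. Theorem~\ref{thm:select} needs a degree bound, while $G$ may have hubs. In this section, we assign a level to each vertex so that a bounded range of levels induces a graph of maximum degree $O(d)$. We also construct local orderings that roughly respect these levels.

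\begin{definition}[Layout]
A \emph{layout} $\omega$ consists of a partition of $V(G)$ into clusters, an ordering of each cluster, and for each vertex $v$ a set $P_\omega(v)$ of neighbors of $v$. This set must contain every neighbor that precedes $v$ in its cluster. We call its members the \emph{parents} of $v$.
\end{definition}

For a finite family $\Omega$ of layouts, $\E_\omega$ denotes the average over $\omega\in\Omega$.

\begin{proposition}[Levels and layouts]\label{prop:layouts}
Let $\Lambda$ be a power of two, and let $0<\zeta\le1/(10\Lambda)$. There is $D=O(\zeta^{-1}\log(n/\zeta))$ such that the following holds whenever $G$ is $d$-degenerate within radius $D$, where $d\ge1$. In $O(D)$ rounds, with high probability, one can compute integer levels $0\le\lambda(v)\le\log(2n)$ and a family $\Omega$ of layouts. The size of $\Omega$ is a power of two and is $O(\Lambda\zeta^{-1}\log n)$, each cluster lies in a ball of radius $D$, and:
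\begin{enumerate}[(L1)]
\item for every $j\ge0$, each vertex $v$ has at most $10\cdot2^jd$ neighbors of level at least $\lambda(v)-j$;
\item each edge is cut in at most a $\zeta$ fraction of the layouts;
\item $P_\omega(v)$ contains all neighbors of $v$ of level at least $\lambda(v)+\Lambda$, and all its members have level greater than $\lambda(v)-\Lambda$;
\item $|P_\omega(v)|\le11d$, and $\E_\omega\max\{|P_\omega(v)|-d,\,0\}\le5d/\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $M=O(\zeta^{-1}\log n)$ independent samples from (F1) with $\gamma=\zeta/2$, where $M$ is a power of two. With high probability, each edge is cut by at most $\zeta M$ of them. Each cluster induces a $d$-degenerate graph. Fix an \emph{initial ordering} of it in which each vertex has at most $d$ earlier neighbors.

For adjacent $u$ and $v$, let $\pi(v,u)$ be the fraction of samples in which $u$ lies in the cluster of $v$ and precedes $v$. For other pairs, put $\pi(v,u)=0$. Then
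\[
\sum_u\pi(v,u)\le d\quad\text{for all }v,\qquad\pi(v,u)+\pi(u,v)\ge1-\zeta\quad\text{for all edges }uv .
\]
View $\pi$ as a matrix, put $t_*=\lceil\log n\rceil$, and define
\[
w(v)=\sum_{t=0}^{t_*}(2d)^{-t}\sum_u\pi^t(u,v),\qquad\lambda(v)=\lfloor\log w(v)\rfloor .
\]
The entries of $\pi^t$ add up to at most $nd^t$. Hence $1\le w(v)\le2n$, and
\[
\sum_u\pi(u,v)w(u)=2d\Big(w(v)-1+(2d)^{-t_*-1}\sum_u\pi^{t_*+1}(u,v)\Big)\le2d\,w(v).
\]
Consequently, for every integer $j$,
\begin{equation}\label{eq:children}
\sum_{u:\,\lambda(u)\ge\lambda(v)+j}\pi(u,v)\le4d\cdot2^{-j}.
\end{equation}
Every neighbor $u$ of $v$ has $\pi(v,u)+\pi(u,v)\ge1/2$. So for $j\ge0$, at most $2(d+4d\cdot2^j)$ of them have level at least $\lambda(v)-j$. This proves (L1).

There is one layout for each sample and each offset $o\in\{0,\dots,\Lambda-1\}$. It uses the clusters of the sample, which gives (L2). Define the \emph{block} of $v$ to be $\lfloor(\lambda(v)+o)/\Lambda\rfloor$. Order each cluster by decreasing block, and within a block by the initial ordering. Let $P_\omega(v)$ consist of all neighbors of $v$ in higher blocks, in whichever cluster they lie, together with the neighbors in the same block and cluster that precede $v$. Then (L3) holds, and $|P_\omega(v)|\le10d+d$ by (L1).

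Finally, $|P_\omega(v)|-d$ is at most the number of neighbors $u$ that lie in a higher block but do not precede $v$ in the initial ordering of its cluster. For a neighbor $u$ with $\lambda(u)>\lambda(v)$, the first condition depends only on the offset and has probability at most $(\lambda(u)-\lambda(v))/\Lambda$. The second depends only on the sample and has probability at most $\pi(u,v)+\zeta$. By \eqref{eq:children} and (L1), the expected number of such neighbors is at most
\[
\frac1\Lambda\sum_{j\ge1}4d\cdot2^{-j}+10\zeta d\le\frac{5d}\Lambda .
\]
This proves (L4).
\end{proof}

\section{The coloring algorithm}\label{sec:coloring}

In this section, we prove Theorem~\ref{thm:main}. A window of $W$ consecutive levels slides from the highest level to the lowest, one level per phase. In each phase, a vertex in the window loses about a $\rho$ fraction of its available colors, while a slightly larger fraction of the vertices in the window get colored. By the time a level leaves the window, its remaining vertices have more available colors than uncolored neighbors on that level, and they can be colored greedily.

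\subsection{Parameters and palettes}

Fix $0<\eps\le1/3$. We choose the following constants, in this order. They depend only on $\eps$.
\begin{enumerate}
\item Let $A=(2/\eps)\ln(10^4/\eps^2)$, $\theta=e^{-A}/2$ and $\mu=\eps^2\theta/500$. Then $10e^{-(1+\eps/2)A}=\mu$.
\item Let $\Lambda$ be a power of two with $10/\Lambda\le\mu$.
\item Let $\rho>0$ be so small that $42\Lambda\rho\le\mu$ and $(1-\rho)^W\ge\theta$, where $W=\lceil A/\rho\rceil$. Then $W>\Lambda$.
\item Let $\gamma=\min\{\mu/(14W^2),\,\rho^2/4\}$, $\Gamma=10\cdot2^{W+\Lambda}$ and $\zeta=\gamma/(2\Gamma)$.
\end{enumerate}
Put $\Delta=\Gamma d$ and $f=\eps\theta d$. Let $q$ be the least power of two with
\[
q\ge\gamma^{-3}\qquad\text{and}\qquad C_1(\rho q)^{-1/40}\log^2(\Delta+2)\le\zeta .
\]
Put $\eta=1/q$ and $m=\lceil\rho q\rceil$, so that $\rho\le m\eta\le\rho+\eta\le1.1\rho$. Since $q=O_\eps(\log^{80}d)$, there is $d_0=d_0(\eps)$ such that for all $d\ge d_0$,
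\begin{equation}\label{eq:dlarge}
q^3\le\eps d,\qquad q\,d^{2/3}\le\gamma d,\qquad 2e\exp(-2d^{1/3}/\Gamma)\big((W+3)\Delta^2+1\big)\le\tfrac12 .
\end{equation}
We assume $d\ge d_0$ until the end of the proof of Theorem~\ref{thm:main}. Let $K$ be a multiple of $q^3$ with $(1+2\eps)d\le K\le(1+3\eps)d$. Note that $K\le2d$.

The colors that a vertex can still use form an arbitrary subset of $[K]$, because its hub neighbors were colored earlier. We therefore need palettes that sample every subset fairly.

\begin{lemma}[Palettes]\label{lem:palettes}
There are families $\mathcal F_1,\dots,\mathcal F_m$, each consisting of $q^2$ subsets of $[K]$ of size $\eta K$, with the following properties.
\begin{enumerate}[(i)]
\item Two sets from different families have exactly $\eta^2K$ colors in common.
\item For every $L\subseteq[K]$ and every $j$, all but at most a $\gamma$ fraction of the sets $C\in\mathcal F_j$ satisfy $\big||L\cap C|-\eta|L|\big|\le\gamma\eta d$.
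\end{enumerate}
\end{lemma}

\begin{proof}
Identify $[K]$ with $\mathbb F_q^3\times[K/q^3]$. The affine planes of $\mathbb F_q^3$ fall into $q^2+q+1$ parallel classes. Since $m\le q$, we can assign $q$ classes to each $j$, using no class twice. Let $\mathcal F_j$ consist of the sets $\Pi\times[K/q^3]$, where $\Pi$ is a plane in one of the classes assigned to $j$. Two nonparallel planes meet in a line, which gives (i).

For (ii), let $g:\mathbb F_q^3\to[0,1]$ be the density of $L$ in each fiber. For a parallel class $u$, let $g_u$ be the function obtained by averaging $g$ over the planes of $u$. For a uniformly random point, the planes containing it in two different classes are independent. So the functions $g_u-\E g$ are the projections of $g-\E g$ onto mutually orthogonal subspaces, and $\sum_u\operatorname{Var}g_u\le\operatorname{Var}g\le1/4$. For uniform $C\in\mathcal F_j$, it follows that $|L\cap C|$ has mean $\eta|L|$ and variance at most $(\eta K)^2/(4q)\le\eta^3d^2$. By Chebyshev's inequality, the bound in (ii) fails with probability at most $\eta/\gamma^2\le\gamma$.
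\end{proof}

\subsection{One phase of the algorithm}

We compute levels and layouts once, by Proposition~\ref{prop:layouts}. At any moment, let $L(v)$ be the set of colors in $[K]$ that appear on no neighbor of $v$, and let $\ell(v)=|L(v)|$. Let $Q_\omega(v)$ be the number of uncolored members of $P_\omega(v)$. The \emph{surplus} of $v$ in the layout $\omega$ is
\[
\sigma_\omega(v)=\ell(v)-(1+\eps)Q_\omega(v).
\]

The phases are numbered $b=\lceil\log(2n)\rceil,\dots,1-W$, in decreasing order. When phase $b$ starts, all vertices of level at least $b+W$ have been colored. Let $X$ be the set of vertices of level at least $b$ that are uncolored at that time, and let $X^+$ be the corresponding set for level at least $b-\Lambda$. By (L1), the graph $G[X^+]$ has maximum degree at most $\Delta$. A superscript $0$ denotes a value at the start of the phase.

\paragraph{Choosing options.}
A phase has $m$ steps. The options for step $j$ are the pairs $(\omega,C)\in\Omega\times\mathcal F_j$. Once each $v\in X$ has chosen options $(\omega_j(v),C_j(v))$, we use the following terms.
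\begin{itemize}
\item An edge of $G[X]$ is \emph{broken} at step $j$ if its endpoints chose different options, or if they chose the same option and its layout cuts the edge. Let $N_j(v)$ be the set of neighbors joined to $v$ by an edge that is broken at step $j$.
\item The vertex $v$ is \emph{unbalanced} at step $j$ if $\big||L^0(v)\cap C_j(v)|-\eta\ell^0(v)\big|>\gamma\eta d$.
\item The vertex $v$ is \emph{short} at step $j$ if $\sigma^0_{\omega_j(v)}(v)<f/2$.
\end{itemize}
We choose the options by applying Theorem~\ref{thm:select} to $G[X]$, with two virtual pendant edges added at each vertex. An edge of $G[X]$ forbids the options whose layout cuts it. The two pendant edges at $v$ forbid the options that would make $v$ unbalanced and short, respectively.

\paragraph{Choosing a pool.}
Call $v\in X$ \emph{eligible} at step $j$ if, when the step starts,
\begin{enumerate}[(E1)]
\item $v$ is neither unbalanced nor short at step $j$;
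\item $|N_j(v)|\le f/20$;
\item at most $\eta f/10$ colors of $C_j(v)$ lie in $L^0(v)\setminus L(v)$.
\end{enumerate}
Let $E_j$ be the set of eligible vertices that are still uncolored. We color a subset $Z_j\subseteq E_j$, called the \emph{pool}. For a set $T$ of vertices, write
\[
\operatorname{dev}_j(T)=\big||T\cap Z_j|-(1+\eps)\eta|T\cap E_j|\big| .
\]
The pool is \emph{regular} if each of the following quantities is at most $d^{2/3}$:
\begin{itemize}
\item for $v\in X$, the three numbers $\operatorname{dev}_j(N_j(v))$, $\operatorname{dev}_j(P_{\omega_j(v)}(v))$ and $\E_\omega\operatorname{dev}_j(P_\omega(v))$;
\item for $v\in X^+$ and $b\le i<b+W$, the value of $\operatorname{dev}_j$ on the set of neighbors of $v$ of level $i$.
\end{itemize}

A regular pool can be found by (F2). Indeed, let each vertex of $E_j$ join the pool independently with probability $(1+\eps)\eta$. Each set $T$ above has at most $\Delta$ members in $X$, so Hoeffding's lemma gives $\E e^{s\operatorname{dev}_j(T)}\le2e^{s^2\Delta/8}$ for $s>0$. By Jensen's inequality, the same bound holds for the average over $\omega$. Hence each condition fails with probability at most $2\exp(-2d^{4/3}/\Delta)$. It shares variables with at most $(W+3)\Delta^2$ others, and so \eqref{eq:dlarge} gives the hypothesis of (F2).

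\paragraph{Coloring the pool.}
Split $Z_j$ into \emph{cells}, putting two vertices together if they chose the same option for step $j$ and lie in the same cluster of its layout. We treat the cells one after another, in any order, and color each cell greedily in the order given by its layout. Each cell lies in a ball of radius $D$, so this can be executed by (F3). Algorithm~\ref{alg:color} summarizes the whole procedure.

\begin{algorithm}[ht]
\DontPrintSemicolon
Compute the levels $\lambda$ and the layouts $\Omega$ by Proposition~\ref{prop:layouts}.\;
\For{$b=\lceil\log(2n)\rceil$ {\bf down to} $1-W$}{
Choose options $(\omega_j(v),C_j(v))$, for $v\in X$ and $j\in[m]$, by Theorem~\ref{thm:select}.\;
\For{$j=1$ \KwTo $m$}{
Find a regular pool $Z_j\subseteq E_j$.\;
Color $Z_j$ cell by cell, giving each $v\in Z_j$ a color from $L(v)\cap C_j(v)$.\;
}
\emph{Finish} level $b+W-1$: color its remaining vertices greedily, giving each $v$ a color from $L(v)$.\;
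}
\caption{Coloring with $K$ colors}
\label{alg:color}
\end{algorithm}

In the next statement, a prime denotes a value after the $m$ steps and before the finishing. We write $U_i(v)$ for the number of uncolored neighbors of $v$ of level $i$.

\begin{proposition}[Effect of one phase]\label{prop:phase}
Suppose that for each $v\in X$, at most an $\eps/50$ fraction of the layouts have $\sigma^0_\omega(v)<f/2$. If the subroutines succeed, then every vertex in every pool receives a color, and the following hold.
\begin{enumerate}[(a)]
\item For $v\in X$, we have $\ell'(v)\ge(1-\rho)\ell^0(v)-10\gamma d$.
\item For $v\in X^+$ and $b\le i<b+W$,
\[
(1-2\rho)U_i^0(v)-\gamma d\ \le\ U_i'(v)\ \le\ \big(1-(1+\eps/2)\rho\big)U_i^0(v)+\gamma d .
\]
\item For $v\in X$, there are numbers $e_\omega\ge0$ with $\E_\omega e_\omega\le\gamma d$ such that
\[
Q'_\omega(v)\le(1-\rho)Q^0_\omega(v)+11\rho d\cdot\mathbf 1_{\lambda(v)<b+\Lambda}+e_\omega .
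\]
\end{enumerate}
\end{proposition}

\begin{proof}
By the choice of $q$, the error term in Theorem~\ref{thm:select} is at most $\zeta$. By (L2), each edge is broken at no more than $2\zeta m$ steps, so
\begin{equation}\label{eq:broken}
\sum_j|N_j(v)|\le2\zeta m\Delta=\gamma md\qquad\text{for all }v\in X .
\end{equation}
By Lemma~\ref{lem:palettes}(ii), each $v\in X$ is unbalanced at no more than $2\gamma m$ steps. By hypothesis, it is short at no more than $(\eps/50+\zeta)m$ steps. We also note that \eqref{eq:dlarge} gives $md^{2/3}\le\gamma d$ and $d^{2/3}\le\gamma\eta d$.

\emph{The pool can be colored.} Let $v\in Z_j$ and $\omega=\omega_j(v)$. When step $j$ starts, (E1) and (E3) give
\[
|L(v)\cap C_j(v)|\ge\eta\ell^0(v)-\gamma\eta d-\eta f/10\ge(1+\eps)\eta Q_\omega^0(v)+\eta\big(\tfrac25f-\gamma d\big).
\]
A neighbor that is colored before $v$ in this step either precedes $v$ in its cell or lies in another cell. In the first case it belongs to $P_\omega(v)$, and in the second to $N_j(v)$. By regularity and (E2), the number of such neighbors is at most
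\[
(1+\eps)\eta Q^0_\omega(v)+\eta f/10+2\gamma\eta d .
\]
Since $\gamma d<f/10$, a color remains for $v$.

\emph{Proof of (a).} Fix $v\in X$, and write $C_j=C_j(v)$. A neighbor colored at step $j$ takes a color in $C_j$ unless it belongs to $N_j(v)$. Let $Y$ be the set of colors taken by the vertices of $\bigcup_j(N_j(v)\cap Z_j)$. By regularity and \eqref{eq:broken},
\[
|Y|\le2\eta\gamma md+md^{2/3}\le2\gamma d .
\]
Separating the unbalanced steps from the others, we also have
\[
\sum_j|L^0(v)\cap C_j|\le m\big(\eta\ell^0(v)+\gamma\eta d\big)+2\gamma m\eta K\le\rho\ell^0(v)+7\gamma d .
\]
Every color that $v$ loses lies in $Y$ or in some $C_j$, so (a) follows.

\emph{Each vertex is eligible at most steps.} A color counted in (E3) at step $j$ lies in $Y$ or in some $C_i$ with $i<j$. By Lemma~\ref{lem:palettes}(i), the total count over all steps is at most
\[
\sum_j\Big|C_j\cap\bigcup_{i<j}C_i\Big|+\sum_j\Big|(Y\cap C_j)\setminus\bigcup_{i<j}C_i\Big|\le\binom m2\eta^2K+|Y|\le2\rho^2d .
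\]
Thus (E3) fails at no more than $20\rho^2d/(\eta f)\le20\rho m/(\eps\theta)$ steps. By \eqref{eq:broken}, condition (E2) fails at no more than $20\gamma m/(\eps\theta)$ steps. Altogether, the fraction of steps at which $v$ is not eligible is at most
\[
\frac\eps{50}+\zeta+2\gamma+\frac{20(\rho+\gamma)}{\eps\theta}\le\frac\eps{10},
\]
where we used $\rho,\gamma\le\mu/42$.

\emph{Proof of (b) and (c).} Let $T\subseteq X$, let $T'$ be the part of $T$ that is uncolored after the $m$ steps, and put $e(T)=\sum_j\operatorname{dev}_j(T)$. Each vertex of $T'$ lies in at least $(1-\eps/10)m$ of the sets $E_j$. Since $|T|-|T'|=\sum_j|T\cap Z_j|$, we obtain
\[
(1+0.8\eps)\rho|T'|-e(T)\ \le\ |T|-|T'|\ \le\ 2\rho|T|+e(T).
\]
As $\rho\le\eps/20$, we have $1/(1+(1+0.8\eps)\rho)\le1-(1+\eps/2)\rho$. Therefore
\begin{equation}\label{eq:progress}
(1-2\rho)|T|-e(T)\le|T'|\le\big(1-(1+\eps/2)\rho\big)|T|+e(T).
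\end{equation}
For (b), take $T$ to be the set of neighbors of $v$ in $X$ of level $i$. Then $e(T)\le\gamma d$ by regularity. For (c), take $T=P_\omega(v)\cap X$ and $e_\omega=e(T)$, so that $\E_\omega e_\omega\le\gamma d$. The other uncolored parents of $v$ have level less than $b$. There are at most $11d$ of them by (L4), and none when $\lambda(v)\ge b+\Lambda$ by (L3). Now \eqref{eq:progress} gives (c).
\end{proof}

\subsection{Correctness and running time}

It remains to check that the hypothesis of Proposition~\ref{prop:phase} holds in every phase, and that each level can be finished.

\begin{proposition}[The surplus persists]\label{prop:surplus}
If the subroutines succeed, then Algorithm~\ref{alg:color} produces a proper coloring of $G$ with colors from $[K]$.
\end{proposition}

\begin{proof}
We argue by induction over the execution, assuming that everything has succeeded so far. Fix a vertex $v$ that is still uncolored. The window contains its level in the $W$ phases $b=\lambda(v),\dots,\lambda(v)-W+1$. We claim that at the start of each of these phases, and again just before the finishing in each of them,
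\begin{equation}\label{eq:invariant}
\sigma_\omega(v)\ge f-\mathcal E_\omega\quad\text{for all }\omega,\qquad\text{where }\mathcal E_\omega\ge0\text{ and }\E_\omega\mathcal E_\omega\le\eps f/100 .
\end{equation}
Let $n_i$ be the number of neighbors of $v$ of level $i$. By (L1), $\sum_{i\ge\lambda(v)}n_i\le10d$. We account separately for the three ways in which the surplus changes.

\emph{Before $v$ enters the window.} Consider the start of phase $\lambda(v)$. The colored neighbors of $v$ have level greater than $\lambda(v)$. By (L3), those that are not parents have level less than $\lambda(v)+\Lambda$. Since $W>\Lambda$, these were colored in pools, during the preceding $\Lambda-1$ phases. In those phases $v$ belonged to $X^+$, so Proposition~\ref{prop:phase}(b) shows that there are at most $20\Lambda\rho d+\Lambda^2\gamma d$ of them. Coloring a parent does not decrease the surplus. Since $K\ge(1+2\eps)d$, at this moment
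\[
\sigma_\omega(v)\ge\eps d-2\max\{|P_\omega(v)|-d,\,0\}-20\Lambda\rho d-\Lambda^2\gamma d .
\]
By (L4), the term involving $|P_\omega(v)|$ has average at most $10d/\Lambda$.

\emph{During the steps of a phase.} Parts (a) and (c) of Proposition~\ref{prop:phase} give
\[
\sigma'_\omega(v)\ge(1-\rho)\sigma^0_\omega(v)-10\gamma d-22\rho d\cdot\mathbf 1_{\lambda(v)<b+\Lambda}-2e_\omega .
\]
Over at most $W$ phases, the subtracted terms have total average at most $12W\gamma d+22\Lambda\rho d$.

\emph{When a level is finished.} Suppose that level $i$ is about to be finished, where $\lambda(v)\le i<\lambda(v)+\Lambda$. The vertex $v$ belonged to $X^+$ in all $W$ phases in which level $i$ was in the window. By Proposition~\ref{prop:phase}(b),
\begin{equation}\label{eq:leftover}
U_i(v)\le\big(1-(1+\eps/2)\rho\big)^Wn_i+W\gamma d\le\tfrac1{10}\mu n_i+W\gamma d .
\end{equation}
Neighbors of level at least $\lambda(v)+\Lambda$ are parents, and coloring them does not decrease the surplus. So finishing the levels above $\lambda(v)$ decreases $\sigma_\omega(v)$ by at most $\mu d+\Lambda W\gamma d$ in total.

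Let $\mathcal E_\omega$ be the sum of all the losses listed so far. Since $(1-\rho)^W\eps d\ge\theta\eps d=f$, we get $\sigma_\omega(v)\ge f-\mathcal E_\omega$. Moreover,
\[
\E_\omega\mathcal E_\omega\le\Big(\frac{10}\Lambda+42\Lambda\rho+\mu+14W^2\gamma\Big)d\le4\mu d\le\frac{\eps f}{100},
\]
which proves \eqref{eq:invariant}.

By Markov's inequality, \eqref{eq:invariant} implies that $\sigma_\omega(v)<f/2$ for at most an $\eps/50$ fraction of the layouts. This is the hypothesis of Proposition~\ref{prop:phase} for the next phase. Finally, suppose that the level of $v$ itself is about to be finished. Then $\ell(v)\ge\E_\omega\sigma_\omega(v)>f/2$. On the other hand, \eqref{eq:leftover} shows that $v$ has at most $\mu d+W\gamma d<f/2$ uncolored neighbors on its own level. So greedy finishing succeeds in any order, and the induction continues.

After phase $1-W$, every level has been finished. Each vertex $v$ received a color from its current set $L(v)$, so the coloring is proper.
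\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $d\le n$, since every graph on $n$ vertices is $n$-degenerate. Replace $d$ by $\max\{d,d_0\}$. The radius $D$ in Proposition~\ref{prop:layouts} is $O_\eps(\log n)$, and this is the only place where we use a hypothesis on $G$. By Proposition~\ref{prop:surplus}, Algorithm~\ref{alg:color} uses at most $(1+3\eps)\max\{d,d_0\}$ colors.

There are $O_\eps(\log n)$ phases, and each has $m\le q=O_\eps(\log^{80}n)$ steps. A step has $|\Omega|q^2=O_\eps(\log^{161}n)$ options, and this number is a power of two. So each call to Theorem~\ref{thm:select}, (F2) or (F3) takes $O_\eps(\log^{O(1)}n)$ rounds, with an absolute exponent. The finishing is also executed by (F3). If we take $N$ to be a sufficiently large polynomial in $n$, then all calls succeed with probability at least $1-n^{-2}$. Now (F4) makes the algorithm deterministic. Replacing $\eps$ by $\eps/3$ completes the proof.
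\end{proof}

\section{Discussion}\label{sec:discussion}

In this paper, we showed that the number of colors needed for fast distributed coloring of $d$-degenerate graphs is $(1+o(1))d$ as $d\to\infty$, uniformly in the size and the maximum degree of the network. The factor of two in earlier bounds comes from committing to one vertex ordering. Our algorithm avoids it by using many local orderings, each for a small share of the colors. The selection theorem lets a number of orderings that does not grow with $n$ serve every vertex.

We did not optimize the constants. Both $C_\eps$ and the exponent $c$ are large, so for small values of $d$ the earlier algorithms in Table~\ref{tab:known} use fewer colors. It would be interesting to determine the least number of colors beyond $d$ that permits a polylogarithmic number of rounds, and to decide whether $O_\eps(\log n)$ rounds suffice in Theorem~\ref{thm:main}.

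Two other directions are left for future work. The first is list coloring. Lemma~\ref{lem:palettes}(i) bounds the overlap of two palettes in terms of the total number of colors, so our proof does not cover lists drawn from an unbounded universe. The second is bandwidth. Computing a layout requires a cluster to learn its whole subgraph, and we do not know whether the factor of two can also be removed when messages have $O(\log n)$ bits.

\end{document}
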